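# Exponential mixing and superdiffusion for the periodic Lorentz gas in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every periodic array of disjoint balls in $\mathbb R^d$, with finite or infinite horizon, we prove that the collision map mixes exponentially and that the trajectory converges to Brownian motion. If the array leaves an open slab free, the normalisation is $\sqrt{t\log t}$ and the covariance is explicit. Otherwise the normalisation is $\sqrt t$ and the covariance is nondegenerate. The radii are fixed, and nothing is assumed about the complexity of singularities. As a consequence, the long-time limit commutes with the Boltzmann–Grad limit.

## 1. Introduction

### 1.1 The model

Let $d\ge2$ and let $L\subset\mathbb R^d$ be a lattice with dual $L^*$. The *scatterers* form a nonempty $L$-periodic family of pairwise disjoint compact convex bodies, finitely many modulo $L$. Their boundaries are $C^3$, with positive definite second fundamental form and outward normal $\nu$. A particle $q(t)$ moves at unit speed outside them and reflects specularly. Let $Q$ be the free region modulo $L$.

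The collision map $T$ acts on the space $M$ of outgoing collision states $(q,v)$ modulo $L$. It preserves the probability measure $d\mu=\mathrm{const}\,(v\cdot\nu)\,dq\,dv$. Let $M_0$ be the full-measure set of states with infinitely many collisions in both time directions, none of them tangential.

For $x\in M_0$, let $O_i,q_i,v_i$ be the scatterer, position and outgoing velocity at collision $i$. Put
$$c_i=v_i\cdot\nu(q_i),\qquad \tau_i=|q_{i+1}-q_i|,\qquad a_i=(O_i,O_{i+1})\bmod L .$$
The sequence $(a_i)$ is the *itinerary* of $x$.

Throughout, we use one qualitative property.

> **(E)** The collision map modulo any finite-index sublattice of $L$ is mixing.

For balls, (E) is the classical theorem of Sinai and Chernov [SC, KSS], whose proof was completed for algebraic scatterers in [BCST02]. **For balls, all our results are therefore unconditional.** For other shapes they hold whenever (E) does.

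### 1.2 What was known

In the plane, Bunimovich and Sinai [BS] proved convergence to Brownian motion for finite horizon. Young [Y98] and Chernov [C99] proved exponential mixing. For infinite horizon, the $\sqrt{t\log t}$ law predicted by Bleher [Bl] was proved by Szász–Varjú [SV] and Dolgopyat–Chernov [DC].

For $d\ge3$ and fixed scatterers, the results were conditional. Chernov [C94] obtained the central limit theorem and Bálint–Tóth [BT08] obtained exponential mixing. Both assume finite horizon and a bound on the complexity of singularities. The complexity condition can fail [BT12], and Nándori and Tóth [NT] recently noted that no table is known to satisfy it. For infinite horizon, Dettmann [De] and Nándori–Szász–Varjú [NSV] determined the tail of the free path and predicted the limiting covariance. The limit theorem itself remained open.

Unconditional results in all dimensions required first letting the radius tend to zero. Marklof and Strömbergsson constructed this Boltzmann–Grad limit [MS1] and found the tails of its transition kernel [MS2]. Using those estimates, Marklof and Tóth [MT] proved superdiffusion for the limiting process.

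### 1.3 Results

Let $\beta(n)$ be the total variation distance between the joint law of $(a_i)_{i\le0}$ and $(a_i)_{i\ge n}$ and the product of their laws.

**Theorem 1 (exponential mixing).** There are $C<\infty$ and $\theta<1$ with $\beta(n)\le C\theta^n$. For each $\alpha\in(0,1]$ there are $C_\alpha<\infty$ and $\theta_\alpha<1$ such that
$$\Big|\int f\cdot f'\circ T^n\,d\mu-\int f\,d\mu\int f'\,d\mu\Big|\le C_\alpha\theta_\alpha^n\|f\|_{C^\alpha}\|f'\|_{C^\alpha}.$$

A *corridor* $H$ is a maximal open slab between two parallel hyperplanes that meets no scatterer. Let $n_H$ be its unit normal, $W_H$ its width, and $V_H$ the volume of its image in $\mathbb R^d/L$. We will see that there are finitely many corridors modulo $L$. Let $\omega_k$ be the volume of the unit ball of $\mathbb R^k$.

In the next two theorems the initial position and velocity have any absolutely continuous law. Convergence is in distribution in $C([0,1],\mathbb R^d)$, as $t\to\infty$.

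**Theorem 2 (superdiffusion).** If there is a corridor, then $s\mapsto (q(st)-q(0))/\sqrt{t\log t}$ converges to Brownian motion with covariance
$$\Sigma=\frac{\omega_{d-1}}{|S^{d-1}|\,|Q|}\sum_{H\bmod L}V_HW_H\,(I-n_H\otimes n_H).$$

The matrix $\Sigma$ is positive definite exactly when there are two nonparallel corridors. This is the case for balls of any radius $r<1/2$ centred on $\mathbb Z^d$.

**Theorem 3 (diffusion).** If there is no corridor, then $s\mapsto(q(st)-q(0))/\sqrt t$ converges to a Brownian motion with positive definite covariance. In particular, this holds when the horizon is finite.

For balls of radius $r$ centred on a lattice of covolume one, the covariance in Theorem 2 is
$$\Sigma_r=\frac{\omega_{d-1}}{2|S^{d-1}|(1-\omega_dr^d)}\sum_{\substack{k\in L^*\text{ primitive}\\ |k|<1/(2r)}}\frac{(1-2r|k|)^2}{|k|}\Big(I-\frac{k\otimes k}{|k|^2}\Big).$$
Primitive vectors have density $1/\zeta(d)$. As in [De], passing to the Riemann integral gives
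$$\lim_{r\to0}r^{d-1}\Sigma_r=\frac{2^{1-d}\omega_{d-1}}{d^2(d+1)\zeta(d)}\,I.$$
This is the covariance of [MT], and the scalar is $1/d$ times the free-path tail constant of [MS2]. So, in the macroscopic units of those papers, **the limits $t\to\infty$ and $r\to0$ commute.** We make no claim about joint limits.

### 1.4 Method

We never follow the fragments of an unstable manifold. Instead, we give each itinerary a weight equal to an inverse Jacobian.

1. Itineraries with no nearly grazing collision can be assigned disjoint regions of phase space, however closely they *miss* other scatterers. This bounds their total weight.
2. A nearly grazing collision has small weight. Together with the first step, this forces the total weight to grow subexponentially.
3. It follows that, with exponentially good tails, there are times at which past and future itineraries can be freely recombined. These times define a Young tower.

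Several ingredients have precedents: length-minimising broken lines [BFK], the monotone quadratic form [LW], sums of Jacobians as a pressure [BD], towers built from concatenable words [Cl], and the truncation in Section 7 [DC].

The constants $C,\kappa>0$ and $\theta<1$ may change from line to line. They depend only on the scatterers and on parameters already fixed.

## 2. Geometry

Let $\tau_{\min}>0$ be the least distance between scatterers. Choose points $z(O)\in O$ periodically, and write $z_i=z(O_i)$. The curvature bounds give two facts, for $q\in\partial O$:

- **(G1)** $\nu(q)\cdot(q-q')\ge\kappa|q-q'|^2$ for all $q'\in O$.
- **(G2)** A line through $q$ with direction $v$ and $|v\cdot\nu(q)|=c$ passes through the centre of a ball of radius $\kappa c^2$ contained in $O$.

### 2.1 Long flights

**Lemma 1.**

(a) There is a finite set $K\subset L^*\setminus\{0\}$ such that every free segment of length $t$ and direction $v$ satisfies $\min_{k\in K}|k\cdot v|\le C/t$.

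(b) $\tau_0\le Cc_0^{-2d}$.

*Proof.* Suppose a smooth periodic function $\psi$ of mean one vanishes on the segment. Averaging its Fourier series along the segment gives
$$1\le\sum_{k\ne0}|\hat\psi(k)|\min\big(1,(t|k\cdot v|)^{-1}\big).\tag{2.1}$$
Take $\psi$ supported inside the scatterers. Choose $K$ so that the remaining nonzero frequencies have $\sum|\hat\psi(k)|\le1/2$. This proves (a).

For (b), let $p$ be the centre given by (G2), and let $D$ exceed the diameters of all scatterers. By pigeonhole in $\mathbb R^d/L$, some integer $1\le m\le Cc_0^{-2d}$ has $\operatorname{dist}(mDv_0,L)<\kappa c_0^2$. Then $p+mDv_0$ is on the forward ray from $q_0$ and inside a scatterer. ∎

### 2.2 Strings

A word $a_m\dots a_{n-1}$ determines scatterers $O_m,\dots,O_n$ up to translation, with consecutive ones distinct. A *string* through the word consists of a unit vector $v_{m-1}$ and points $q_i\in O_i$ satisfying the following condition. With $\tau_i=|q_{i+1}-q_i|$ and $v_i=(q_{i+1}-q_i)/\tau_i$,
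$$v_i-v_{i-1}\text{ lies in the outward normal cone of }O_i\text{ at }q_i\qquad(m\le i<n).$$

Put $c_i=|v_i-v_{i-1}|/2$. If $c_i=0$, the string goes straight through $O_i$. If $c_i>0$, it reflects specularly and $c_i=v_i\cdot\nu(q_i)$. Billiard trajectories are strings, but a string may cross other scatterers between its vertices.

Strings exist for any prescribed $v_{m-1}$ and $q_n$: minimise $v_{m-1}\cdot q_m+\sum\tau_i$ over the other points. We write
$$S(i,j)=\sum_{i\le l<j}c_l .$$
For two strings through the same scatterers, primes refer to the second, and we put $u_i=q_i'-q_i$ and $w_i=v_i'-v_i$.

**Lemma 2.** There is $\kappa_0>0$ such that, for $m\le j<n$,
$$c_j|u_j|^2+|w_j|^2\le C\big(|w_{m-1}|e^{-\kappa_0S(m,j)}+|u_n|e^{-\kappa_0S(j,n)}\big).$$
Also $|S(i,j)-S'(i,j)|\le C\sqrt{j-i}$ for $m\le i\le j\le n$. Two billiard trajectories through $O_m,\dots,O_n$ with the same $v_{m-1}$ coincide if they have the same $q_n$, or the same $v_n$.

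*Proof.* Let $F_i=u_i\cdot w_{i-1}$ and $G_i=u_i\cdot w_i$. The normal cone condition and (G1) give $G_i-F_i\ge\kappa c_i|u_i|^2$. Moreover,
$$F_{i+1}-G_i=(\tau_i'v_i'-\tau_iv_i)\cdot w_i=\tfrac12(\tau_i+\tau_i')|w_i|^2.$$
Hence $F_i\le G_i\le F_{i+1}$ and
$$F_{i+1}-F_i\ge\kappa(c_i|u_i|^2+|w_i|^2)\ge\kappa c_i|G_i|.\tag{2.2}$$
If $F_i\ge0$, then $F_{i+1}\ge(1+\kappa c_i)F_i$. If $F_{i+1}\le0$, then $|F_i|\ge(1+\kappa c_i)|F_{i+1}|$. Therefore
$$-C|w_{m-1}|e^{-\kappa_0S(m,j)}\le F_j\le C|u_n|e^{-\kappa_0S(j,n)},$$
and (2.2) gives the first claim.

Summing (2.2) gives $\sum|w_i|^2\le C$. Since $2|c_i-c_i'|\le|w_i|+|w_{i-1}|$, the second claim follows by Cauchy–Schwarz.

In the last claim, $F_m=0$ and either $F_n=0$ or $G_n=0$. All intermediate increments then vanish. ∎

### 2.3 Wave fronts

Consider a string with all $c_i>0$. We recall the standard wave-front formulas [SC, BCST03], regarding curvature operators as symmetric matrices on $\mathbb R^d$ that annihilate the velocity. The curvatures $B_i$ and $B_i^+$ before and after collision $i$ satisfy
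$$B_i^+=\Pi_iB_i\Pi_i+\Theta_i,\qquad B_{i+1}=B_i^+(I+\tau_iB_i^+)^{-1}.\tag{2.3}$$
Here $\Pi_i$ is the reflection in $\nu(q_i)^\perp$. With $\mathrm{II}$ the second fundamental form,
$$\xi\cdot\Theta_i\xi=2c_i\,\mathrm{II}\big(\xi-c_i^{-1}(\xi\cdot\nu(q_i))v_i\big).$$
On $v_i^\perp$, all eigenvalues of $\Theta_i$ are at least $\kappa c_i$, and the largest is at least $\kappa/c_i$. Put
$$\gamma_i=\det(I+\tau_iB_i^+)^{-1}.$$

Write $\gamma_i^{(m)}$ for its value when the recursion starts from $B_m=0$, and put $g_n=\prod_{0\le i<n}\gamma_i^{(0)}$. We always have $0\le B_i\le I/\tau_{\min}$. The recursion preserves the order on symmetric matrices, so
$$\gamma_i^{(m)}\le\gamma_i^{(0)}\qquad(m\le0\le i).\tag{2.4}$$

Flight $i$ multiplies the cross-section of a beam by $1/\gamma_i$, and reflections preserve it. Writing $e=v_{-1}$, we get
$$d\mu=\mathrm{const}\;g_nc_n\,de\,dq_n=\mathrm{const}\;\frac{g_n}{\det{}'B_n^+}\,de\,dv_n,\tag{2.5}$$
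where $\det'$ is taken on $v_n^\perp$. These identities, and the preservation of $\mu$ from one collision to the next, are local. They remain true when other scatterers are ignored.

By (2.5) and the injectivity in Lemma 2, any measurable $E\subset M_0$ on which $a_0\dots a_{n-1}$ is constant satisfies
$$\mu(E)\le C\sup_Eg_n.\tag{2.6}$$

**Lemma 3.** Take two strings through $O_m,\dots,O_n$ with all $c_i,c_i'>0$, and initial curvatures $0\le B_m,B_m'\le I/\tau_{\min}$. Put
$$\Delta_i=\min(c_i,c_i')^{-2}(|u_i|+|w_i|+|u_{i+1}|).$$
After decreasing $\kappa_0$ if necessary, for $m\le j<n$ we have
$$|\log\gamma_j-\log\gamma_j'|\le C\tau_j\Big(\|B_m-B_m'\|e^{-\kappa_0S(m,j)}+\sum_{i=m}^j\Delta_ie^{-\kappa_0S(i,j)}\Big).$$

*Proof.* Let $b_i=\|B_i-B_i'\|$. The formulas above give $\|B_i^+-B_i'^+\|\le b_i+C\Delta_i$ and $|\tau_i-\tau_i'|\le\Delta_i$. With $P=(I+\tau_iB_i^+)^{-1}$ and $P'=(I+\tau_iB_i'^+)^{-1}$,
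$$B_i^+P-B_i'^+P'=P(B_i^+-B_i'^+)P'.$$
On $v_i^\perp$ we have $\|P\|\le e^{-\kappa_0c_i}$. The component along $v_i$ is $w_i^{\mathsf T}B_i'^+P'$, which has norm at most $|w_i|/\tau_{\min}$. Replacing $\tau_i$ by $\tau_i'$ in $B_i'^+P'$ costs $C\Delta_i$. Thus
$$b_{i+1}\le e^{-\kappa_0c_i}b_i+C\Delta_i.$$
Differentiating $\log\det(I+\tau B)$ gives $|\log\gamma_j-\log\gamma_j'|\le C\tau_j(b_j+\Delta_j)$, and the lemma follows. ∎

## 3. Subexponential growth of the total weight

A *history* $h$ consists of an integer $m\le0$, scatterers $O_m,\dots,O_0$ modulo a common translation by $L$, and a unit vector $e$. Let $[h]\subset M_0$ be the set of states with these past scatterers and with $v_{m-1}=e$. For a word $a=a_0\dots a_{n-1}$, let $[a]\subset M_0$ be its cylinder. For $f\ge0$ on $M_0$, define
$$Z_n(f)=\sup_h\sum_{a}\ \sup_{x\in[h]\cap[a]}f(x)\prod_{0\le j<n}\gamma_j^{(m)}(x).$$
Empty suprema are zero. We identify events with their indicators, and write $Z_n=Z_n(1)$ and $Z_0=1$.

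The functional $Z_n$ is subadditive in $f$. For $n,k\ge1$ it satisfies
$$Z_{n+k}(f\cdot f'\circ T^n)\le Z_n(f)Z_k(f'),\qquad \int f\,d\mu\le CZ_n(f).\tag{3.1}$$
The first inequality holds because a history followed by a word is again a history. The second follows from (2.5) and Lemma 2, using histories with $m=0$.

### 3.1 One step

Given a history, start the recursion (2.3) from $B_m=0$. Let $\lambda(x)$ be the least eigenvalue of $B_0^+$ on $v_0^\perp$. It can be arbitrarily small. The next lemma shows that the direction of flight is then almost determined.

**Lemma 4.** For every history $h$ and every $b>0$, the set $\{v_0(x):x\in[h],\ \lambda(x)\le b\}$ is covered by two balls of radius $Cb$.

*Proof.* We may assume $b$ is small. Follow the trajectory backwards from just after collision $0$ for time $1/(2b)$, stopping earlier if we pass collision $m$. Consider the least principal curvature of the front. During backward flight its reciprocal decreases at unit rate. Across collision $i$ the curvature drops by at least $\kappa c_i$.

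The curvature therefore stays in $[0,2b]$, and its total increase is at most $(2b)^2/(2b)=2b$. So $\sum c_i\le Cb$ over the collisions passed, and the velocity turns by at most $Cb$.

If collision $m$ was passed, then $|v_0-e|\le Cb$. Otherwise, let $j'$ be the next collision going backwards. The path from $q_{j'}$ to $q_0$ has length at least $1/(2b)$, and all its velocities are within $Cb$ of $v_0$. Hence $|z_{j'}-z_0|\ge1/(4b)$.

Let $j\ge j'$ be the largest negative index with $|z_j-z_0|\ge1/(4b)$. This index depends only on $h$ and $b$, and $v_0$ is within $Cb$ of the direction of $z_0-z_j$. ∎

**Lemma 5.**

(a) $Z_1(c_0^{-1/2})\le C$.

(b) For every history $h$ and every $t\ge\tau_{\min}$,
$$\int_{[h]\cap\{\tau_0\ge t\}}\frac{dv_0}{\det'B_0^+}\le Ct^{-1-1/(4d)}.$$

In (b), the set $[h]$ is parametrised by $v_0$, as Lemma 2 permits.

*Proof.* (a) The eigenvalue bounds give
$$\gamma_0\le Cc_0\tau_0^{-1}(1+\tau_0\lambda)^{-(d-2)}.$$
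Classify the points of $[h]$ by two powers of $2$. The first is the $t\ge1$ with $t\le1+\tau_0<2t$. The second is the least $b\in[1/t,1]$ with $b\ge\min(\lambda,1)$. By Lemma 1(b), on this class
$$c_0^{-1/2}\gamma_0\le Ct^{-1-1/(4d)}(tb)^{-(d-2)}.$$

By Lemma 4, which is not needed if $b=1$, the scatterer $O_1$ lies in one of two tubes of length $Ct$ and radius $Ctb$. By Lemma 1(a), it also lies in one of $|K|$ slabs of width $C$. So there are at most $Ct(tb)^{d-2}$ choices of $O_1$, and the class contributes at most $Ct^{-1/(4d)}$. There are $O(\log 2t)$ values of $b$, so the sum over classes converges.

(b) Classify by the power of two $b\le1$ with $b/2<\min(\lambda,1)\le b$. By Lemmas 1(a) and 4, the possible directions have measure at most $Cb^{d-2}/t$. On the class, $\det'B_0^+\ge\kappa b^{d-2}/c_0$. Finally,
$$c_0\le C\min(b,t^{-1/(2d)})\le Cb^{1/2}t^{-1/(4d)},$$
by $\lambda\ge\kappa c_0$ and Lemma 1(b). Sum over $b$. ∎

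### 3.2 Packing

For $0<s<1/2$, let $E_{n,s}=\{c_i\ge s\text{ for }0\le i\le n\}$. This condition places no restriction on near misses.

**Lemma 6.** Fix $0\le j<n$. For each word $a$ in some set of words of length $n$, choose $x_a\in[a]\cap E_{n,s}$. There are pairwise disjoint sets $\mathcal G_a\subset M$, each consisting of states $(q_j',v_j')$ of strings through $a$, such that
$$\mu(\mathcal G_a)\ge(s/n)^{C}g_n(x_a).$$
In particular, $\sum_ag_n(x_a)\le(n/s)^C$ and, by (2.4), $Z_n(E_{n,s})\le(n/s)^C$.

*Proof.* Put $\delta=(s/n)^{C_1}$, with $C_1$ a large constant. Consider the strings through $a$ whose data $v_{-1}'\in S^{d-1}$ and $q_n'\in\partial O_n$ are within $\delta$ of those of $x_a$. Let $\mathcal G_a$ be the set of their states at time $j$.

By Lemma 2, all positions and velocities of these strings are within $\delta'=C(\delta/s)^{1/2}$ of those of $x_a$. So the strings meet each of $O_0,\dots,O_n$ with incidence cosine at least $s/2$. Lemma 2 also shows that each choice of data gives exactly one string. By Lemmas 1(b) and 3,
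$$|\log g_n'-\log g_n|\le Cn^2s^{-2d-2}\delta'\le1.$$
The word and the state at time $j$ determine the string. Hence (2.5) gives $\mu(\mathcal G_a)\ge\kappa s\delta^{2d-2}g_n(x_a)$.

Suppose strings through different words $a$ and $a'$ share their state at time $j$. Follow them forwards or backwards to the first place where the words differ. There, a single ray hits two different scatterers, each with incidence cosine at least $s/2$. Say it first hits $O$, the one prescribed by $a$.

By (G2), the segment of the $a'$-string passes through $O$ at depth at least $\kappa s^2$. The corresponding flight of the true trajectory $x_{a'}$ is within $\delta'<\kappa s^2$ of that segment. It therefore enters the interior of $O$, which is impossible. ∎

**Proposition 7.** $Z_n=e^{o(n)}$.

*Proof.* By (3.1) and Lemma 5(a), the sequence $Z_n$ is finite, submultiplicative and bounded below. So $P=\lim n^{-1}\log Z_n$ exists, $P\ge0$, and $Z_n\ge e^{Pn}$. Lemma 5(a) also gives $Z_1(c_0<s)\le Cs^{1/2}$. Splitting according to whether some $c_j$ is less than $s$,
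$$Z_{n+1}\le Z_n(E_{n,s})Z_1+\sum_{j=0}^nZ_j\,Z_1(c_0<s)\,Z_{n-j}\le Z_1(n/s)^{C}+s^{1/2}e^{Pn+o(n)}.$$
If $P>0$, take $s=e^{-Pn/(2C)}$. Both terms then have exponential rate less than $P$, a contradiction. ∎

## 4. Cut times

If $S(0,k)<2\chi k$, then $\prod_{0\le i<k}c_i\le(2\chi)^k$ by the arithmetic–geometric mean inequality. By (3.1) and Lemma 5(a), we can therefore fix $\chi\in(0,1)$ such that
$$Z_k\big(S(0,k)<2\chi k\big)\le(C\sqrt{2\chi})^k\le e^{-k}.\tag{4.1}$$
Fix $\varepsilon=\kappa_0\chi^2/(200d)$.

For a string, let $\sigma_j$ be the minimum of $c_j$ and the distance from $[q_j,q_{j+1}]$ to the scatterers other than $O_j$ and $O_{j+1}$. Call the word $a_{j-\ell}\dots a_{j+\ell-1}$ *safe* if **every** string through it satisfies
$$S(j-\ell,j)\ge\chi\ell,\qquad S(j,j+\ell)\ge\chi\ell,\qquad\sigma_j\ge e^{-\varepsilon\ell}.\tag{4.2}$$
We call $j$ the centre and $\ell$ the radius of the word. A safe word guarantees that its central flight is a real billiard flight, however the word is extended.

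**Lemma 8.** Let $U_\ell$ be the event that $a_0\dots a_{2\ell-1}$ is unsafe. There is $\alpha>0$ with $Z_{2\ell+1}(U_\ell)\le e^{-\alpha\ell}$ for all large $\ell$.

*Proof.* Put $\eta=e^{-\varepsilon\ell}$ and $s=\eta^{\delta}$, where $\delta\in(0,1/2]$ is chosen below. By (4.1) and Proposition 7, the points with $S(0,\ell)<2\chi\ell$ or $S(\ell,2\ell)<2\chi\ell$ contribute at most $e^{-\ell+o(\ell)}$. As in the proof of Proposition 7, the points outside $E_{2\ell,s}$ contribute at most $s^{1/2}e^{o(\ell)}$.

Let $x\in U_\ell$ be any other point. By Lemma 2, for large $\ell$ every string through its word satisfies the first two inequalities of (4.2). Every such string also satisfies
$$|u_\ell|+|u_{\ell+1}|+|w_{\ell-1}|+|w_\ell|\le Cs^{-1/2}e^{-\kappa_0\chi\ell}\le\eta .$$
In particular, $c_\ell'\ge s-\eta\ge\eta$. Since the word is unsafe, the central flight of $x$ must pass within $2\eta$ of a third scatterer $O$.

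The central segment of every string through this word then comes within $3\eta$ of $O$, and penetrates $O$ to depth at most $\eta$. Its endpoints are at distance at least $\tau_{\min}$ from $O$. By convexity, the whole line containing the segment also penetrates to depth at most $\eta$.

The lines that come within $3\eta$ of $O$ and penetrate to depth at most $\eta$ have invariant measure at most $C\eta$. This is Cauchy's formula applied to the parallel bodies of $O$. On each scatterer, $\mu$ is a constant multiple of that measure on the outgoing lines. By Lemma 1(b), there are at most $Cs^{-2d^2}$ choices of $O$.

Apply Lemma 6 with $n=2\ell$ and $j=\ell$ to any selection of such points, one for each word. The sets $\mathcal G_a$ are disjoint and lie in a set of measure $Cs^{-2d^2}\eta$. By (2.4) and (3.1), these points contribute at most $(2\ell/s)^{C_2}\eta$, with $C_2\ge1$ independent of $\delta$. Take $\delta=1/(2C_2)$. ∎

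For a bi-infinite word, let $\rho_j\in\{1,2,\dots,\infty\}$ be the least radius of a safe subword centred at $j$. Given an integer $N$, call $t\in\mathbb Z$ a *cut time* if
$$\rho_j\le N+|j-t|\qquad\text{for all }j\in\mathbb Z.\tag{4.3}$$

**Proposition 9.** For $N$ large enough, $\mu(\text{no cut time in }[0,n])\le C\theta^n$.

*Proof.* Let $n\ge N$. If $t$ is not a cut time, then for some $j$ the word with centre $j$ and radius $\ell=N+|j-t|$ is unsafe. The integer interval $[j-\ell,j+\ell]$ contains $t$. So, on the event in question, $[0,n]$ is covered by such unsafe intervals, all of radius at least $N$.

By Lemma 8 and (3.1), the probability that one of them has radius greater than $n$ is at most $\sum_{\ell>n}C(n+2\ell+1)e^{-\alpha\ell}$.

Otherwise, they all lie in $[-2n,3n]$. Taking every other interval of a minimal subcover gives a disjoint family of total cardinality at least $n/2$. Its radii sum to at least $n/6$, and it has $p\le3n/N$ members.

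Apply (3.1), with Lemma 8 on these intervals and the bound $Z_k\le Ce^{\alpha k/100}$ on the gaps. The probability that all intervals of a given family are unsafe is at most $C^{p+2}e^{-\alpha n/10}$, where $C$ does not depend on $N$. The number of families is $\exp(O(nN^{-1}\log N))$. For large $N$ the total is exponentially small. ∎

Fix such an $N$.

## 5. Proof of Theorem 1

We use two standard results. A one-sided Markov shift with an invariant measure is *Gibbs–Markov* if the logarithm of its Jacobian is uniformly Hölder on $1$-cylinders and the images of these cylinders have measure bounded below.

**Fact A** ([MU, Chapter 2], after Sinai's reduction to a one-sided potential). Let $\Omega$ be the space of bi-infinite paths in a strongly connected graph with finitely many vertices and countably many edges. Let $\varphi:\Omega\to\mathbb R$ have Birkhoff sums $\varphi_k$. Assume:

- $|\varphi(\omega)-\varphi(\omega')|\le C\theta^k$ whenever $k\ge0$ and the edges with indices $-k,\dots,k$ agree;
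- for every finite set of edges, the sum of $\sup e^{\varphi_k}$ over paths of $k$ edges from that set is at most $e^{o(k)}$.

Then there are $P\le0$ and an ergodic invariant probability $\mathfrak m$ such that $\mathfrak m[e_0\dots e_{k-1}]\asymp e^{\varphi_k-kP}$ uniformly on cylinders. The one-sided shift with this measure is Gibbs–Markov.

**Fact B** ([Y98, Y99]; see [KKM] for uniform constants). Consider a tower over a full-branch Gibbs–Markov map. Suppose the return time is constant on branches, has an exponential tail, and has values with greatest common divisor $1$. Then probability densities on the base converge to equilibrium exponentially in total variation, uniformly over densities with a given bound on their Hölder norm.

### 5.1 Coding

Let $Y\subset M_0$ be the set where $0$ is a cut time, $\mu_Y$ the conditioned measure, and $R$ the return time to $Y$. By Proposition 9, $\mu(Y)>0$ and $R$ has an exponential tail.

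At a cut time $t$, record the *vertex* $a_{t-N}\dots a_{t+N-1}$. For consecutive cut times $t<t'$, record the *edge* $a_{t-N}\dots a_{t'+N-1}$. Keep only the vertices and edges of positive probability. There are finitely many vertices, because (4.2), (4.3) and Lemma 1(b) bound the flights they contain. The graph is strongly connected by ergodicity.

Any bi-infinite path in this graph defines a bi-infinite word. We claim that **its cut times are exactly the junctions of its edges**.

Let $t<t'$ be consecutive junctions and let $t\le j\le t'$. In any itinerary containing this edge, $\rho_j\le N+\min(j-t,t'-j)$. So the shortest safe word at $j$ lies inside the edge, and $\rho_j$ is determined by the edge alone. This gives (4.3) at every junction. Whether a time between $t$ and $t'$ is a cut time depends only on the $\rho_j$ with $t\le j\le t'$, since the other inequalities follow from those for $t$ and $t'$. Thus no new cut times appear, and the claim holds.

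Take strings through longer and longer subwords. A diagonal limit is a string through the whole word. By (4.2), all its $\sigma_j$ are positive, so it is a billiard trajectory in $M_0$. For every cut time $t$ and every $k\ge0$, it satisfies
$$c_{t\pm k}\ge e^{-\varepsilon(N+k)},\qquad \min\{S(t,t+k),\,S(t-k,t)\}\ge\chi(k-N)/2.\tag{5.1}$$

To prove the second bound, set $j_0=t$ and $j_{l+1}=j_l+\rho_{j_l}$. Then $S(t,j_l)\ge\chi(j_l-t)$ and $j_{l+1}-t\le2(j_l-t)+N$. Take the last $j_l\le t+k$. The backward bound is proved in the same way.

By (5.1) and Lemma 2, the trajectory is unique. Thus the return map to $Y$ is isomorphic to the shift on $\Omega$, with some invariant measure that we still call $\mu_Y$.

### 5.2 The measure is Gibbs

Suppose two coded trajectories share their edges between cut times $t_-<t_+$. Put $D_j=\min(j-t_-,t_+-j)$. Lemma 2 and (5.1) give, for $t_-\le j<t_+$,
$$\Delta_j\le Ce^{(3\varepsilon-\kappa_0\chi/4)D_j}\le Ce^{-\kappa_0\chi D_j/8}.$$

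Apply Lemma 3 from time $t_-$, with arbitrary initial curvatures. If $i-t_-\le\chi D_j/4$, then $S(i,j)\ge\chi D_j/4-C$, by (5.1) and $c_l\le1$. Every other $i\le j$ has $D_i\ge\chi D_j/4$. So the bracket in Lemma 3 is at most $Ce^{-\kappa_0\chi^2D_j/32}$. Since $\tau_j\le Ce^{2d\varepsilon D_j}$, our choice of $\varepsilon$ yields
$$|\log\gamma_j-\log\gamma_j'|\le Ce^{-\varepsilon D_j}.\tag{5.2}$$

Let $\gamma_j^{(-\infty)}>0$ be the monotone limit of $\gamma_j^{(m)}$ as $m\to-\infty$. Define
$$\varphi=\sum_{0\le j<R}\log\gamma_j^{(-\infty)}.$$
If the edges $-k,\dots,k$ agree, then $D_j\ge k+\min(j,R-j)$ for $0\le j<R$. So (5.2) gives the first hypothesis of Fact A. Applied to one trajectory with two initial curvatures, (5.2) also gives
$$e^{\varphi_k}\asymp g_{t_k},\tag{5.3}$$
where $t_k$ is the $k$-th positive cut time.

Now consider paths of $k$ edges taken from a fixed finite set. They satisfy $t_k\le Ck$, and $c_j\ge s$ on $[0,t_k]$ for some fixed $s>0$. Such a path is determined by its end vertices and by its word on $[0,t_k)$. By (5.3) and Lemma 6, the total weight of these paths is at most polynomial in $k$. This is the second hypothesis of Fact A.

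By (2.6), (5.3) and $P\le0$, we have $\mu_Y\le C\mathfrak m$ on cylinders. Since $\mu_Y$ is invariant and $\mathfrak m$ is ergodic, $\mu_Y=\mathfrak m$.

### 5.3 Mixing

Fix a vertex, and let $Y_*\subset Y$ be the set of points at that vertex. Cutting paths at their visits to it gives a full shift on the countable alphabet of *excursions*. This induced shift is again Gibbs–Markov.

Given any past, each allowed next edge $e$ has conditional probability comparable to $\mu_Y[e]$. Hence the number of edges in an excursion has an exponential tail. For the same reason, $\int e^{\kappa t_k}d\mu_Y\le C^k$ for small $\kappa$.

Let $R_*$ be the number of collisions in an excursion. Split the event $R_*>n$ according to whether the excursion has more than $\delta n$ edges, with $\delta$ small. The two bounds just obtained show that $R_*$ has an exponential tail. Its values have greatest common divisor $1$, because $R_*$ is a first return time and $T$ is mixing.

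Let $t\ge1$ be the first positive time at which the orbit of a $\mu$-random point visits $Y_*$. By Kac's formula, $t$ has an exponential tail. Condition on $t$ and on all excursions that end by time $t$. This determines $(a_i)_{i\le0}$.

By the Gibbs–Markov property, the conditional law of the later excursions has a density of uniformly bounded Hölder norm. By Fact B, the conditional law of $(a_i)_{i\ge n}$ is within $C\theta^{n-t}$ of its stationary law when $t\le n$. Therefore
$$\beta(n)\le\mu(t>n/2)+C\theta^{n/2}.$$

Finally, by Lemma 2 and (4.2), the cylinder of a safe word with centre $0$ and radius $\ell$ has exponentially small diameter in $M$. The unsafe words have exponentially small total measure by Lemma 8. So a Hölder function differs in $L^1$ from its conditional expectation given $a_{-\ell},\dots,a_{\ell-1}$ by an exponentially small amount. Taking $\ell=\lfloor n/3\rfloor$ gives the correlation bound. ∎

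## 6. The flight vectors

Let $X_i=z_{i+1}-z_i=\tau_iv_i+O(1)$. This is a function of $a_i$. We write $\mathbb E$ for expectation under $\mu$, and put $\bar\tau=\mathbb E\tau_0<\infty$. By time reversal, $X_0$ has a symmetric law, and $(\tau_0,\tau_n)$ has the same law as $(\tau_n,\tau_0)$.

The next lemma is essentially due to [De, NSV]. We include a short proof of the form we need.

**Lemma 10.**

(a) $\mu(\tau_0>A)\le CA^{-2}$, and as $A\to\infty$,
$$\mathbb E[X_0\otimes X_0;\,|X_0|\le A]=(2\bar\tau\Sigma+o(1))\log A.$$

(b) If there is no corridor, then $\tau_0\in L^p$ for some $p>2$.

*Proof.* Let $\psi$ be continuous on $S^{d-1}$. Let $\Lambda_t(\psi)$ be the integral of $\psi(v)$, for normalised Liouville measure on $Q\times S^{d-1}$, over the states that fly freely for time $t$. The flow is a suspension over $T$, so
$$\mathbb E[\psi(v_0)(\tau_0-t)^+]=\bar\tau\Lambda_t(\psi).\tag{6.1}$$

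By Lemma 1(a), only directions within $C/t$ of one of the hyperplanes $k^\perp$, $k\in K$, contribute. The overlaps between distinct hyperplanes have measure $O(t^{-2})$. Lemma 1(a) also shows that every corridor is parallel to one of these hyperplanes. Hence there are finitely many corridors modulo $L$.

Fix one of the hyperplanes, with unit normal $\mathbf n$. Write
$$v=\sqrt{1-y^2/t^2}\;e+(y/t)\mathbf n,\qquad e\in S^{d-1}\cap\mathbf n^\perp,\quad|y|\le C,$$
so that $dv=(1+o(1))t^{-1}dy\,de$. The segment from $q$ to $q+tv$ crosses the slab between the heights $\mathbf n\cdot q$ and $\mathbf n\cdot q+y$.

(a) If this slab lies in a corridor, the segment is free. Suppose instead that it contains a ball lying inside a scatterer. The segment spends a time proportional to $t$ near the height of the ball's centre. For almost every $e$, the flow in direction $e$ on $\mathbf n^\perp/(L\cap\mathbf n^\perp)$ is minimal, so the segment is blocked for large $t$.

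The pairs $(q,y)$ whose slab lies in $H$ have measure $V_HW_H$. By dominated convergence,
$$t\Lambda_t(\psi)\longrightarrow\Lambda(\psi):=\frac1{|Q||S^{d-1}|}\sum_HV_HW_H\int_{S^{d-1}\cap n_H^\perp}\psi(e)\,de .$$
With (6.1), this gives the tail bound and also $A\,\mathbb E[\tau_0;\tau_0>A]\le C$. Integrating (6.1) over $0\le t\le A$ now gives
$$\mathbb E[\psi(v_0)\tau_0^2;\,\tau_0\le A]=(2\bar\tau\Lambda(\psi)+o(1))\log A.$$
Finally, $\Lambda(v\otimes v)=\Sigma$, and replacing $\tau_0v_0$ by $X_0$ costs $O(1)$.

(b) Put $\delta=1/(2d)$. Directions with $|y|\le t^{-\delta}$ have measure $O(t^{-1-\delta})$, so suppose $|y|>t^{-\delta}$. Since there is no corridor, the middle hyperplane of the slab meets a closed scatterer. Shrinking that scatterer towards the meeting point produces a ball of radius $\kappa|y|$ inside both the scatterer and the slab.

If the segment is free, the projection to $\mathbf n^\perp/(L\cap\mathbf n^\perp)$ of a subsegment of length $\kappa t$ must avoid a ball of radius $\varrho=\kappa t^{-\delta}$. Apply (2.1) in this torus to a standard bump function on that ball. The moduli of its Fourier coefficients do not depend on the centre, and their sum is $O(\varrho^{1-d})$.

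Integrating (2.1) over $e$ shows that the possible $e$ have measure $O(\varrho^{1-d}t^{-1}\log t)=O(t^{-\delta})$. Hence $\Lambda_t(1)=O(t^{-1-\delta})$. By (6.1), $\mu(\tau_0>2t)=O(t^{-2-\delta})$. ∎

Although $X_0$ may have infinite variance, its correlations at nonzero times are summable.

**Lemma 11.** If $f,f'$ are real functions of $a_0$ with $|f|,|f'|\le|X_0|$, then
$$|\operatorname{Cov}(f,f'\circ T^n)|\le C\theta^n\qquad(n\ge1),$$
uniformly in $f$ and $f'$.

*Proof.* Put $\delta=1/(4d)$. We estimate $\mu(\tau_{-1}\ge A,\ \tau_{n-1}\ge A')$ using the second formula in (2.5), with $n-1$ in place of $n$. There are three factors:

- by Lemma 1(a), $e=v_{-1}$ lies in a set of measure $C/A$;
- for each $e$ and each word $a_0\dots a_{n-2}$, Lemma 5(b) bounds the integral of $1/\det'B_{n-1}^+$ over $v_{n-1}$ by $CA'^{-1-\delta}$;
- for each $e$, the suprema of $g_{n-1}$ over the words sum to at most $CZ_{n-1}$.

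Using Proposition 7 and time reversal, we obtain
$$\mu(\tau_0\ge A,\ \tau_n\ge A')\le e^{o(n)}(AA')^{-1}A_*^{-\delta},\qquad A_*=\max(A,A').$$

Decompose $f$ and $f'\circ T^n$ according to the dyadic sizes $A$ of $1+|X_0|$ and $A'$ of $1+|X_n|$. By the last display and Lemma 10(a), the covariance of two pieces is at most $e^{o(n)}A_*^{-\delta}$ in absolute value. By Theorem 1, it is also at most $CA_*^2\theta^n$.

The geometric mean of these bounds, with weight $\delta/8$ on the second, is at most $A_*^{-\delta/2}\theta^{\delta n/8}e^{o(n)}$. Sum over the dyadic $A$ and $A'$. ∎

## 7. Proofs of Theorems 2 and 3

We first treat the partial sums of the $X_i$ under $\mu$.

### 7.1 With a corridor

Put
$$b=\sqrt{n\log n},\qquad A=\sqrt n/\log^3n,\qquad p=\lceil\log^3n\rceil,\qquad p'=\lceil\log^2n\rceil .$$
Write $X_i=X_i'+X_i''+X_i'''$, according to whether $|X_i|\le A$, $A<|X_i|\le b$, or $|X_i|>b$. Each part is centred, by symmetry.

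By Theorem 1, any collection of at most $n$ blocks of the itinerary, separated by gaps of length at least $p'$, is within total variation $n\beta(p')=o(1)$ of a collection of independent blocks. We may therefore treat such blocks as independent.

*Large flights.* The probability that $X_i'''\neq0$ for some $0\le i<n$ is at most $Cn/b^2$, which tends to zero.

*Intermediate flights.* Lemma 10 gives $\mathbb E|X_0''|^2\le C\log\log n$ and $\mathbb E|X_0''|\le C/A$. By Lemma 11,
$$\mathbb E\Big(\sum_{0\le i<p}|X_i''|\Big)^2\le Cp\log\log n+(Cp/A)^2\le Cp\log\log n.$$
Divide $[0,n)$ into blocks of length $p$. Apply Kolmogorov's inequality separately to the sums over even blocks and over odd blocks. Within blocks, use Chebyshev's inequality and a union bound. For every $\eta>0$, this gives
$$\mu\Big(\max_{k\le n}\Big|\sum_{i<k}X_i''\Big|>\eta b\Big)\le\frac{Cn\log\log n}{\eta^2b^2}+o(1)\longrightarrow0.$$

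*Small flights.* By Lemmas 10 and 11, a sum of $k$ consecutive $X_i'$ has covariance $k(\bar\tau\Sigma+o(1))\log n$, uniformly in $k$. Divide $[0,n)$ into alternating blocks of lengths $p$ and $p'$. Every partial sum within a block is $O(pA)=o(b)$.

The short blocks have total variance $O((n/p)p'\log n)=o(b^2)$. They are negligible by Kolmogorov's inequality. The long-block sums, treated as independent, are identically distributed, centred and uniformly $o(b)$. Their total covariance is $(\bar\tau\Sigma+o(1))b^2$.

By the functional Lindeberg theorem, $s\mapsto b^{-1}\sum_{i<sn}X_i$ converges to Brownian motion with covariance $\bar\tau\Sigma$.

### 7.2 Without a corridor

The sequence $(X_i)$ is stationary, centred and exponentially strongly mixing, and it lies in $L^p$ for some $p>2$. By the invariance principle for such sequences [KP], $s\mapsto n^{-1/2}\sum_{i<sn}X_i$ converges to Brownian motion with covariance
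$$\Gamma=\sum_{k\in\mathbb Z}\mathbb E[X_0\otimes X_k].$$

Suppose $\xi\cdot\Gamma\xi=0$ for some $\xi\ne0$. On $Y_*$, let $J=\sum_{0\le i<R_*}X_i$. It takes values in $L$, depends only on the current excursion, and has mean zero by Kac's formula. It lies in $L^2$ by Hölder's inequality and the exponential tail of $R_*$.

Let $F$ be the one-sided shift on excursions, $\mathcal L$ its transfer operator, and $f=\xi\cdot J$. The function $\mathcal Lf$ is Hölder. By the spectral gap of a full-branch Gibbs–Markov map, so is $h=\sum_{k\ge1}\mathcal L^kf$. The function $f+h-h\circ F$ is annihilated by $\mathcal L$. The martingale central limit theorem therefore shows that $k^{-1/2}\sum_{i<k}f\circ F^i$ has a Gaussian limit of variance $\|f+h-h\circ F\|_2^2$.

The invariance principle and the ergodic theorem for $R_*$ show that this limit is zero. So $f=h\circ F-h$, everywhere by continuity. Evaluating at the fixed points of $F$ gives $\xi\cdot J=0$ for every excursion.

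Choose a sublattice $L'\subset L$ of index two that contains $L\cap\xi^\perp$. Modulo $L'$, the set $Y_*$ has two lifts. Each is invariant under the first return map to their union. This contradicts (E), so $\Gamma$ is positive definite.

### 7.3 Continuous time and initial laws

Replacing $x$ by $Tx$ changes the rescaled partial-sum process by a quantity that tends to zero in probability. Since $T$ is ergodic, Zweimüller's theorem [Z] extends both invariance principles to every probability measure absolutely continuous with respect to $\mu$. An absolutely continuous initial law for the flow induces such a law for the first collision.

By the ergodic theorem, the number of collisions up to time $st$ is $st/\bar\tau+o(t)$ almost surely, uniformly for $s\in[0,1]$. By Lemma 10, the longest of the first $n$ flights is $o(\sqrt{n\log n})$ in probability. It is $o(\sqrt n)$ in probability if there is no corridor.

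The time change therefore divides the covariance by $\bar\tau$. This gives the covariance $\Sigma$ in Theorem 2 and the covariance $\Gamma/\bar\tau$ in Theorem 3. ∎
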